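# An Alt–Caffarelli–Friedman estimate for the p-Laplacian and Lipschitz regularity in two-phase problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Alt–Caffarelli–Friedman product estimate and the sharp Friedland–Hayman inequality for the $p$-Laplacian, for every $1<p<\infty$ and in every dimension. The two phases may have different exponents. We deduce that viscosity solutions of two-phase problems for the $p(x)$- and $q(x)$-Laplacians are Lipschitz under a very general free boundary condition. We also prove that local minimizers of $\int|\nabla u^+|^p+|\nabla u^-|^q$ are Lipschitz, which answers a question of Colombo, Kim and Shahgholian.

## 1. Introduction

Throughout, $n\ge2$, $t^\pm=\max(\pm t,0)$ and $\Delta_{p(x)}u=\operatorname{div}(|\nabla u|^{p(x)-2}\nabla u)$. An exponent $p(\cdot)$ is *admissible* if it is Lipschitz and $1<\inf p\le\sup p<\infty$. Divergence-form equations are understood weakly, and all others in the viscosity sense.

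### 1.1. Known results

Let $u,v\ge0$ be subharmonic in $B_1$, with $uv=0$. The monotonicity formula of Alt, Caffarelli and Friedman [ACF] gives
$$\sup_{B_r}u\,\sup_{B_r}v\le Cr^2\sup_{B_1}u\,\sup_{B_1}v .$$
This estimate is the basis of Lipschitz regularity in two-phase free boundary problems; see [CJK] for equations with a right-hand side. It rests on the Friedland–Hayman inequality [FH]: if $u$ and $v$ are nonzero and homogeneous, their degrees add up to at least $2$.

The lack of such a tool for the $p$-Laplacian is a long-standing obstacle, stressed again in 2026 by Ferrari and Lederman [FL]. The best previous results that we know are the following.

* Dipierro and Karakhanyan [DK1] proved Lipschitz continuity for minimizers of the two-phase Bernoulli functional with the same constant $p$ in both phases; see also [BF]. In [DK2] they obtained a discrete monotonicity formula for these minimizers at non-flat points, for $n=2$ and $p$ close to $2$.
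* De Silva and Savin [DS] proved Lipschitz continuity for viscosity solutions with the same fully nonlinear operator in both phases. Their free boundary condition is $u_\nu^+=G(u_\nu^-)$, with $G$ asymptotically linear.
* Ferrari and Lederman [FL] proved it for $\Delta_pu=f$ with one constant $p$. Their assumptions include $\partial_tG\to1$ and $\partial_t^2G=O(1/t)$ as $t\to\infty$. When $G$ is only comparable to $t$, they obtain Hölder continuity.
* Caffarelli, De Silva and Savin [CDS] allow two different uniformly elliptic operators and a general $G$, but only for $n=2$.
* Colombo, Kim and Shahgholian [CKS] proved Hölder continuity for local minimizers of $\int|\nabla u^+|^p+|\nabla u^-|^q$. They left Lipschitz regularity open, calling it "a very challenging issue".

### 1.2. New results

Set
$$a=\frac{\sqrt{p-1}}{\sqrt{p-1}+\sqrt{q-1}},\qquad b=1-a,\qquad \Theta(r)=\frac1r\Big(\sup_{B_r}u\Big)^a\Big(\sup_{B_r}v\Big)^b .$$

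**Theorem 1.** *Let $u,v\ge0$ be bounded and continuous in $B_1$, with $uv=0$.*

*(i) Let $p,q\in(1,\infty)$. If $\Delta_pu\ge0$ in $\{u>0\}$ and $\Delta_qv\ge0$ in $\{v>0\}$, then*
$$\Theta(r)\le C(n,p,q)\,\Theta(R)\qquad\text{for }0<r\le R\le1 .$$

*(ii) Suppose the same inequalities hold with admissible exponents $p(\cdot),q(\cdot)$, and compute $a,b$ from $p(0),q(0)$. Then $\Theta(r)\le C$ for $0<r\le1$. Here $C$ depends only on $n$, the exponents and upper bounds for $u,v$.*

For weak subsolutions in $B_1$, part (i), Caccioppoli's inequality and the local maximum principle give the integral form
$$\Big(r^{-n}\!\int_{B_r}|\nabla u|^p\Big)^{a/p}\Big(r^{-n}\!\int_{B_r}|\nabla v|^q\Big)^{b/q}\le C\|u\|_{L^p(B_1)}^a\|v\|_{L^q(B_1)}^b,\qquad r\le\tfrac14 .$$

**Corollary 2 (nonlinear Friedland–Hayman inequality).** *Suppose that $u,v$ in Theorem 1(i) are nonzero and homogeneous of degrees $\alpha_1,\alpha_2$. Then*
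$$\sqrt{p-1}\,(\alpha_1-1)+\sqrt{q-1}\,(\alpha_2-1)\ge0 .$$
*In particular, $\alpha_1+\alpha_2\ge2$ when $p=q$. Equality holds for $u=x_1^+$, $v=x_1^-$. Moreover, Theorem 1(i) is false for every other pair of positive weights with sum $1$.*

Next, consider continuous solutions in $B_1$ of
$$\begin{cases}\Delta_{p(x)}u=f&\text{in }\{u>0\},\\ \Delta_{q(x)}u=f&\text{in }\{u\le0\}^\circ,\\ u_\nu^+=G(u_\nu^-,\nu,x)&\text{on }\partial\{u>0\}.\end{cases}\tag{1}$$
The last condition has the following meaning, as in [DS, FL]. Let $z\in\partial\{u>0\}$ and $s,t>0$, and let $\psi\in C^2$ satisfy $\psi(z)=0$ and $\nabla\psi(z)=\nu$, with $|\nu|=1$. If $s\psi^+-t\psi^-$ touches $u$ from below at $z$, then $s\le G(t,\nu,z)$. If it touches from above, then $s\ge G(t,\nu,z)$.

**Theorem 3.** *Let $p,q$ be admissible and $f\in L^\infty$. Suppose there are $\kappa,\Gamma>0$ such that*
$$G(\kappa,\nu,x)<\Gamma\quad\text{and}\quad G(\Gamma,\nu,x)>\kappa\qquad\text{for all }\nu,x.\tag{2}$$
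*Then every bounded solution of (1) is Lipschitz in $B_{1/2}$. The constant depends only on $n,p,q,\kappa,\Gamma$ and bounds for $\|f\|_\infty$ and $\|u\|_\infty$.*

Condition (2) holds whenever $G(1,\cdot,\cdot)$ is bounded and $G\to\infty$ uniformly as $t\to\infty$. No continuity, monotonicity or growth rate is required of $G$. Theorem 3 is new even when $p=q\ne2$ is constant and $f=0$.

**Theorem 4.** *(i) Let $p,q$ be admissible and $Q_\pm,f\in L^\infty$. Every continuous local minimizer of*
$$J(u)=\int\frac{|\nabla u^+|^{p(x)}}{p(x)}+\frac{|\nabla u^-|^{q(x)}}{q(x)}+Q_+\chi_{\{u>0\}}+Q_-\chi_{\{u<0\}}+fu$$
*is locally Lipschitz.*

*(ii) Let $p,q\in(1,\infty)$. Every local minimizer of $\int_\Omega|\nabla u^+|^p+|\nabla u^-|^q$ is locally Lipschitz. If $\overline B_1\subset\Omega$, then*
$$\|\nabla u^+\|^p_{L^\infty(B_{1/2})}+\|\nabla u^-\|^q_{L^\infty(B_{1/2})}\le C(n,p,q)\big(\|u^+\|^p_{L^\infty(B_1)}+\|u^-\|^q_{L^\infty(B_1)}\big).$$

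Part (ii) settles the problem of [CKS].

Theorems 1(i) and 3 also hold for rotation-invariant, homogeneous, uniformly elliptic operators, such as Pucci's; see the remarks after their proofs. Unlike [DS], we do need rotation invariance. We do not construct an exactly monotone quantity, and we do not classify the cases of equality in Corollary 2.

### 1.3. Method

To handle variable exponents, we use an idea of Fernández Bonder, Martínez and Wolanski for the one-phase problem [FMW, Remark B.3 and Lemmas 4.1, B.4]. They write the $p(x)$-Laplacian as a uniformly elliptic operator plus a drift of size $|\log|\nabla u||$. They then absorb the drift in the strict convexity of a radial barrier, which compensates for the lack of scale invariance.

Our main estimate is proved in doubled variables. The barrier is a strictly concave function of $|x-y|$, and we compare it with $u(x)^av(y)^b$. This product vanishes on the diagonal because $uv=0$, so the free boundary is never tested. The concavity of $t^as^b$ produces one bad term. That term cancels exactly when $a:b=\sqrt{p-1}:\sqrt{q-1}$.

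Doubling variables with a concave modulus is the method of Ishii and Lions [IL], an analytic counterpart of reflection coupling [LR]. It was applied to a two-phase problem for the infinity Laplacian in [ATU]. The new ingredients here are the weighted product and a bootstrap that handles right-hand sides.

## 2. A class of equations

Fix $0<\lambda\le\Lambda$, and let $\mathcal M^+(X)=\Lambda\operatorname{tr}X^+-\lambda\operatorname{tr}X^-$ for symmetric matrices $X$. Let $F$ satisfy
$$F(X)-F(Y)\le\mathcal M^+(X-Y),\qquad F(tP^TXP)=tF(X)\tag{3}$$
for all $t\ge0$ and all orthogonal $P$. The dual operator $F^*(X)=-F(-X)$ also satisfies (3), and
$$F(X)+F^*(Y)\le\mathcal M^+(X+Y).\tag{4}$$
For Theorems 1–4 one may take $F=F^*=\operatorname{tr}$.

For $m>0$ and $\xi\ne0$, put
$$S_m(\xi)=I+(m-1)\frac{\xi\otimes\xi}{|\xi|^2},\qquad F_m(\xi,X)=F\big(S_m(\xi)XS_m(\xi)\big).$$
All coefficients $m,m_1,m_2$ below are functions on $B_1$ satisfying
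$$m_0^{-1}\le m\le m_0,\qquad|m(x)-m(y)|\le m_0|x-y|^\sigma,$$
where $m_0\ge1$ and $\sigma\in(0,1]$ are fixed. Fix also $K,k>0$, and let
$$H(t)=K(t^{1/2}+t^{-k}).$$
We call $n,\lambda,\Lambda,m_0,\sigma,K,k$ the *data*.

**Definition.** A continuous function $u$ is an *$(F,m)$-subsolution* if
$$F_{m(x)}(\nabla\phi,D^2\phi)\ge-|\nabla\phi|\,H(|\nabla\phi|)\quad\text{at }x$$
whenever $\phi\in C^2$, $u-\phi$ has a local maximum at $x$, and $\nabla\phi(x)\ne0$. It is an *$(F,m)$-solution* if, in addition, $-u$ is an $(F^*,m)$-subsolution.

By continuity, the inequality extends to all $(\xi,X)$ in the closed superjet $\overline J^{2,+}u(x)$ with $\xi\neq0$. Multiplying $u$ by a positive constant changes only $K$.

**Lemma 5.** *Let $p$ be admissible and $f_0\ge0$ a constant. If $u$ is continuous and $\Delta_{p(x)}u\ge-f_0$, then $u$ is a $(\operatorname{tr},\sqrt{p-1})$-subsolution with $k=\sup p-1$. If $f_0=0$, this holds with any $k>0$. In both cases $K$ depends only on $p,f_0,k$.*

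*Proof.* Put $m=\sqrt{p-1}$. As in [FMW], if $\phi\in C^2$ and $\nabla\phi\ne0$, then almost everywhere
$$\Delta_{p(x)}\phi=|\nabla\phi|^{p-2}\Big(\operatorname{tr}_m(\nabla\phi,D^2\phi)+\log|\nabla\phi|\,\nabla p\cdot\nabla\phi\Big).\tag{5}$$
Let $\phi$ touch $u$ from above at $x_0$, with $t=|\nabla\phi(x_0)|>0$. Adding $|x-x_0|^4$ makes the contact strict. We claim that at $x_0$
$$\operatorname{tr}_m(\nabla\phi,D^2\phi)\ge-t\big(\|\nabla p\|_\infty|\log t|+f_0t^{1-p(x_0)}\big).$$
Otherwise $\Delta_{p(x)}\phi<-f_0$ a.e. in a small ball $B$ around $x_0$. For small $\eta>0$, the function $h=(u-\phi+\eta)^+\chi_B$ is nonzero and compactly supported in $B$. Testing with it gives
$$0\le\int\big(|\nabla u|^{p-2}\nabla u-|\nabla\phi|^{p-2}\nabla\phi\big)\cdot\nabla h\le\int(f_0+\Delta_{p(x)}\phi)\,h<0,$$
a contradiction. The claim implies the lemma. ∎

## 3. The two-point estimate

Given $m_1,m_2$, set
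$$a(x)=\frac{m_1(x)}{m_1(x)+m_2(x)},\qquad b(x)=1-a(x),\qquad a_0=\frac1{1+m_0^2},\qquad\varepsilon=\frac{a_0}{2k}.$$
Then $a(x),b(x)\ge a_0$.

**Proposition 6.** *Let $B=B_R(x_0)$, with $\overline B\subset B_1$ and $R\le\frac12$. Let $u,v\in C(\overline B)$ satisfy $0\le u,v\le1$ and $uv=0$. Assume that $u$ is an $(F,m_1)$-subsolution in $B\cap\{u>0\}$ and that $v$ is an $(F^*,m_2)$-subsolution in $B\cap\{v>0\}$.*

*Write $a=a(x_0)$ and $b=b(x_0)$. Let $\beta\in(0,1]$, and suppose that*
$$\Big(\frac{u(x)}{|x-y|}\Big)^a+\Big(\frac{v(y)}{|x-y|}\Big)^b\le C_0|x-y|^{\beta-1-\varepsilon}\quad\text{whenever }u(x)v(y)>0.\tag{6}$$
*Then for all $x,y\in\overline B$,*
$$u(x)^av(y)^b\le C\big(|x-y|^\beta+|x-x_0|^2+|y-x_0|^2\big),\tag{7}$$
*where $C$ depends only on the data, $\beta$, $R$ and $C_0$.*

Hypothesis (6) is used only to control the term $t^{-k}$ in $H$.

*Proof.* Translate so that $x_0=0$. Put $\gamma=\sigma/4$, and define on $[0,1]$
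$$\omega(r)=Lr^\beta\quad\text{if }\beta<1,\qquad\omega(r)=L\Big(2r-\frac{r^{1+\gamma}}{1+\gamma}\Big)\quad\text{if }\beta=1.$$
The constants $N\ge R^{-2}$ and $L\ge4N/\beta$ will be chosen in Step 5. In both cases, for $0<r\le1$,
$$\omega\ge r\omega'\ge\beta Lr^\beta\ge r^\beta,\qquad\omega'\ge4N,\qquad0<-r\omega''\le\omega'.\tag{8}$$
Let
$$\varphi(x,y)=\omega(|x-y|)+N(|x|^2+|y|^2).$$
It suffices to prove $u(x)^av(y)^b\le\varphi(x,y)$. Suppose instead that the difference has a maximum $\tau>0$ on $\overline B\times\overline B$, attained at $(\bar x,\bar y)$.

Then $u(\bar x),v(\bar y)>0$. Since $uv=0$, we have $\bar x\ne\bar y$. Write
$$r=|\bar x-\bar y|,\qquad e=\frac{\bar x-\bar y}r,\qquad\delta^2=|\bar x|^2+|\bar y|^2,\qquad w=u(\bar x)^av(\bar y)^b .$$
From now on $\omega,\omega',\omega''$ are evaluated at this $r$. We have
$$\omega+N\delta^2<w\le1.\tag{9}$$
Hence $\delta<R$, so both points are interior. Also $r\le(\beta L)^{-1/\beta}$.

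The vectors
$$\xi=\nabla_x\varphi=\omega'e+2N\bar x,\qquad\zeta=\nabla_y\varphi=-\omega'e+2N\bar y$$
satisfy, by (8),
$$|\xi-\omega'e|\le\tfrac12\delta\omega',\qquad|\zeta+\omega'e|\le\tfrac12\delta\omega'.\tag{10}$$
In particular, $\omega'/2\le|\xi|,|\zeta|\le2\omega'$. All constants in Steps 1–4 are independent of $N$ and $L$.

*Step 1: the matrix inequality.* The function
$$aw\log u(x)+bw\log v(y)-w\log(\varphi(x,y)+\tau)$$
has a local maximum at $(\bar x,\bar y)$. There $\varphi+\tau=w$, so $w\log(\varphi+\tau)$ has gradient $(\xi,\zeta)$ and Hessian $D^2\varphi-w^{-1}D\varphi\otimes D\varphi$.

The theorem on sums [CIL, Theorem 3.2], with a sufficiently small parameter, gives
$$(\xi,X')\in\overline J^{2,+}(aw\log u)(\bar x),\qquad(\zeta,Y')\in\overline J^{2,+}(bw\log v)(\bar y)$$
such that
$$\begin{pmatrix}X'&0\\0&Y'\end{pmatrix}\le D^2\varphi-\frac1wD\varphi\otimes D\varphi+I .$$
Put
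$$X=X'+\frac{\xi\otimes\xi}{aw},\qquad Y=Y'+\frac{\zeta\otimes\zeta}{bw}.$$
By the chain rule, $\frac{u(\bar x)}{aw}(\xi,X)\in\overline J^{2,+}u(\bar x)$ and $\frac{v(\bar y)}{bw}(\zeta,Y)\in\overline J^{2,+}v(\bar y)$.

Let $S_1=S_{m_1(\bar x)}(\xi)$ and $S_2=S_{m_2(\bar y)}(\zeta)$. By homogeneity, the subsolution inequalities become
$$F(S_1XS_1)\ge-|\xi|H(g_1),\qquad F^*(S_2YS_2)\ge-|\zeta|H(g_2),\tag{11}$$
where
$$g_1=\frac{u(\bar x)|\xi|}{aw},\qquad g_2=\frac{v(\bar y)|\zeta|}{bw}.$$

Since $a+b=1$, we have the identity $\frac{s^2}a+\frac{t^2}b-(s+t)^2=\frac{(bs-at)^2}{ab}$. Let $\Pi=I-e\otimes e$. The matrix inequality then gives, for all $h,h'\in\mathbb R^n$,
$$\begin{aligned}Xh\cdot h+Yh'\cdot h'\le{}&\omega''\,\big(e\cdot(h-h')\big)^2+\frac{\omega'}r|\Pi(h-h')|^2\\&+\frac{(b\,\xi\cdot h-a\,\zeta\cdot h')^2}{abw}+3N(|h|^2+|h'|^2).\end{aligned}\tag{12}$$

*Step 2: the cancellation.* Let $P=I-2e\otimes e$. For a unit vector $z$, put $t=z\cdot e$ and choose
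$$h=S_1z,\qquad h'=S_2Pz .$$
By (10) and the Hölder continuity of $m_i$, we have $S_i=S_{m_i(0)}(e)+O(\delta^\sigma)$. Therefore
$$h=\Pi z+m_1(0)te+O(\delta^\sigma),\qquad h'=\Pi z-m_2(0)te+O(\delta^\sigma).$$
It follows that
$$e\cdot(h-h')=(m_1(0)+m_2(0))\,t+O(\delta^\sigma),\qquad\Pi(h-h')=O(\delta^\sigma).$$
Using (10) again,
$$b\,\xi\cdot h-a\,\zeta\cdot h'=\omega'\big[(b\,m_1(0)-a\,m_2(0))\,t+O(\delta^\sigma)\big]=O(\omega'\delta^\sigma),$$
because $b\,m_1(0)=a\,m_2(0)$. This is where the choice of weights is used.

Insert these relations in (12). By (8) and (9), we have $w\ge r\omega'$, $|\omega''|\le\omega'/r$ and $N\le\omega'$. We obtain
$$Z:=S_1XS_1+PS_2YS_2P\le-c|\omega''|\,e\otimes e+C\omega'\Big(\frac{\delta^{2\sigma}}r+1\Big)I .$$

*Step 3: adding the equations.* By (11), the orthogonal invariance of $F^*$, and (4),
$$-2\omega'\big(H(g_1)+H(g_2)\big)\le\mathcal M^+(Z)\le-c\lambda|\omega''|+C\omega'\Big(\frac{\delta^{2\sigma}}r+1\Big).$$
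Thus
$$\frac{r|\omega''|}{\omega'}\le C\big(\delta^{2\sigma}+r+rH(g_1)+rH(g_2)\big).\tag{13}$$

*Step 4: the drift.* Since $u\le1$ and $w\ge r\omega'$, we have $g_1\le C/r$. For a lower bound, note that $u(\bar x)/w=(w/v(\bar y))^{b/a}$. Then (8), (9) and (6) give
$$g_1\ge\frac12r^{\beta-1}\Big(\frac{r^\beta}{v(\bar y)}\Big)^{b/a}=\frac12\Big[r^{\beta-1}\Big(\frac{v(\bar y)}r\Big)^{-b}\Big]^{1/a}\ge\frac12\Big(\frac{r^\varepsilon}{C_0}\Big)^{1/a}.$$
As $k\varepsilon/a\le\frac12$, these bounds give $H(g_1)\le Cr^{-1/2}$. The same argument applies to $g_2$. So (13) becomes
$$\frac{r|\omega''|}{\omega'}\le C_1(\delta^{2\sigma}+r^{1/2}),\tag{14}$$
where $C_1$ depends only on the data and $C_0$.

*Step 5: conclusion.* Suppose first that $\beta<1$. Then (14) and (9) give
$$1-\beta\le C_1\big(N^{-\sigma}+(\beta L)^{-1/(2\beta)}\big).$$
This is false if we choose first $N$ and then $L$ large. The proposition is therefore proved for $\beta<1$.

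Now let $\beta=1$. Since $|x-y|\le1$, hypothesis (6) also holds with $\beta=\frac12$. The case just proved gives $w\le C_2(r^{1/2}+\delta^2)$. Choose $N\ge2C_2$. Then (9) yields $\delta^2\le r^{1/2}$, and (14) gives
$$\frac\gamma2\,r^{\sigma/4}\le2C_1r^{\sigma/2}.$$
Since $0<r\le1/L$, this is false for large $L$. ∎

**Proof of Theorem 1.** In (i), rescale so that $R=1$ and $\sup_{B_1}u=\sup_{B_1}v=1$; the claim is trivial if either function vanishes on $B_R$. In (ii), divide by a constant so that $u,v\le1$.

By Lemma 5, we may take $F=\operatorname{tr}$, $m_1=\sqrt{p-1}$, $m_2=\sqrt{q-1}$ and $k=a_0/2$. Then $\varepsilon=1$, so (6) holds in $\overline B_{1/2}$ with $\beta=1$ and $C_0=2$.

Taking the supremum over $x,y\in B_r$ in (7) gives $\Theta(r)\le C$ for $r\le\frac12$. For $r\ge\frac12$ we have $\Theta(r)\le2$. ∎

*Remark.* With $m_1=m_2=1$, the same proof gives (i) with $a=b=\frac12$ whenever $F(D^2u)\ge0$ and $F^*(D^2v)\ge0$ in the positivity sets, for any $F$ satisfying (3).

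**Proof of Corollary 2.** By homogeneity, $\Theta(r)=c\,r^{a\alpha_1+b\alpha_2-1}$ with $c>0$. This is bounded as $r\to0$, so $a\alpha_1+b\alpha_2\ge1$, which is the stated inequality.

For the last assertion we use the planar solutions of Krol' and Aronsson [Kr, Ar]. For $\alpha$ near $1$, there is a positive $\alpha$-homogeneous $p$-harmonic function, vanishing on the sides, in the sector of opening
$$\theta_p(\alpha)=\pi\Big(1-\frac{\alpha-1}{\sqrt{\alpha^2+\alpha(2-p)/(p-1)}}\Big).$$
Here $\theta_p(1)=\pi$ and $\theta_p'(1)=-\pi\sqrt{p-1}$.

Take complementary sectors of openings $\pi(1-t)$ and $\pi(1+t)$. Extend the corresponding solutions by zero, and constantly in the other $n-2$ variables. Their degrees are
$$\alpha_1=1+\frac t{\sqrt{p-1}}+O(t^2),\qquad\alpha_2=1-\frac t{\sqrt{q-1}}+O(t^2).$$
If $a'\ne a$, then $a'\alpha_1+(1-a')\alpha_2<1$ for small $t$ of a suitable sign. So the estimate with weights $a',1-a'$ fails. ∎

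## 4. A general Lipschitz estimate

The only information we need on the free boundary is the following condition, for some fixed $\kappa,\Gamma>0$.

> **(T)** Suppose $u(z)=0$, $\psi\in C^2$, $\psi(z)=0$ and $|\nabla\psi(z)|=1$. Then $\Gamma\psi^+-\kappa\psi^-$ touches neither $u$ nor $-u$ from below at $z$.

**Theorem 7.** *Let $u\in C(B_1)$, with $|u|\le1$, be an $(F,m_1)$-solution in $\{u>0\}$ and an $(F,m_2)$-solution in $\{u<0\}$. Assume (T). Then $u$ is Lipschitz in $B_{1/2}$, with a constant depending only on the data, $\kappa$ and $\Gamma$.*

The hypotheses are invariant under $(u,F,m_1,m_2)\mapsto(-u,F^*,m_2,m_1)$. Every statement about the positive phase therefore has a counterpart for the negative phase.

### 4.1. An interior estimate

**Lemma 8.** *Let $0\le u\le1$ be an $(F,m)$-solution in $B_s(x_1)\subset B_1$. Then $u$ is Lipschitz in $B_{s/2}(x_1)$ with constant at most $C(1+s^{-1}\sup_{B_s(x_1)}u)$, where $C$ depends only on the data.*

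*Proof.* Put $h=\max(s,\sup u)$, so that $s\le h\le1$. The function $u(x_1+sx)/h$ is a solution in $B_1$, with $H(t)$ replaced by $sH(ht/s)\le H(t)$. So we may assume $B_s(x_1)=B_1$.

Suppose that for some $\beta\in[0,1)$ and every $\rho<1$,
$$|u(x)-u(y)|\le C_\rho|x-y|^\beta\quad\text{in }B_\rho .$$
This is true for $\beta=0$. We prove it for $\beta'=\min(1,\beta+\varepsilon)$; finitely many steps then give the lemma.

Let $R=(1-\rho)/2$. It suffices to consider $x_0,y_0\in B_\rho$ with $|x_0-y_0|\le R$ and $u(x_0)>u(y_0)$. Put $t=\frac12(u(x_0)+u(y_0))$. We apply Proposition 6 in $B_R(x_0)$ to $(u-t)^+$ and $(u-t)^-$, with $m_1=m_2=m$, so that $a=b=\frac12$.

If $u(x)>t>u(y)$, both $u(x)-t$ and $t-u(y)$ are at most $C|x-y|^\beta$. The left side of (6) is thus at most
$$C|x-y|^{(\beta-1)/2}\le C|x-y|^{\beta'-1-\varepsilon}.$$
So (7) holds with exponent $\beta'$. At $(x_0,y_0)$ it gives $\frac12(u(x_0)-u(y_0))\le C|x_0-y_0|^{\beta'}$. ∎

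### 4.2. Radial barriers

For the rest of this section, $u$ is as in Theorem 7, and constants may also depend on $\kappa$ and $\Gamma$. Fix $\mu\ge1$ with
$$\lambda m_0^{-2}(\mu+1)\ge\Lambda(n-1)+1 .$$

**Lemma 9.** *Let $\phi=A|x-x_1|^{-\mu}+A'$ with $A>0$. Let $D\Subset B_1\setminus\{x_1\}$ be open, with $|x-x_1|\,H(|\nabla\phi|)<1$ in $D$. Suppose that $u\ge\phi$ on $\partial D$ and that $u\ne0$ in $D\cap\{u<\phi\}$. Then $u\ge\phi$ in $D$.*

*Proof.* Otherwise $u-\phi$ has a negative minimum at some $x\in D$, and $u(x)\ne0$. Put $g=|\nabla\phi(x)|$ and $\rho=|x-x_1|$. Let $m$ be the value at $x$ of the coefficient of the phase containing $x$. The supersolution inequality gives
$$F_m(\nabla\phi,D^2\phi)\le gH(g)<g/\rho .$$
On the other hand, $S_mD^2\phi\,S_m$ has the eigenvalue $m^2(\mu+1)g/\rho$ once and the eigenvalue $-g/\rho$ with multiplicity $n-1$. Since $F(X)\ge-\mathcal M^+(-X)$, we get $F_m(\nabla\phi,D^2\phi)\ge g/\rho$, a contradiction. ∎

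Put $d(x)=\min\big(1,\operatorname{dist}(x,\{u=0\})\big)$. The next lemma is the only place where (T) is used.

**Lemma 10.** *There are $M,c_0,d_0>0$ with the following property. If $0<d=d(x_0)\le d_0$, $\overline B_{2d}(x_0)\subset B_1$ and $u(x_0)\ge Md$, then*
$$\min_{\overline B_{2d}(x_0)}u\le-c_0d .$$

*Proof.* Translate so that $x_0=0$, and take $M\ge1$. Note that $u>0$ in $B_d$.

*Step 1: $u\ge c_1u(0)$ in $\overline B_{d/4}$.* We derive this Harnack-type bound from Lemma 8 and a barrier, in the spirit of [LPS].

Let $x_1$ maximize $(d/4-|x|)^\mu u(x)$ over $\overline B_{d/4}$, and put $2s=d/4-|x_1|>0$. Then
$$u\le2^\mu u(x_1)\ \text{ in }B_s(x_1),\qquad s^\mu u(x_1)\ge(d/8)^\mu u(0),\qquad u(x_1)\ge u(0)\ge s .$$
By Lemma 8, $u\ge u(x_1)/2$ in $\overline B_{\theta s}(x_1)$, where $\theta\in(0,\frac12)$ depends only on the data.

In the annulus $D=\{\theta s<|x-x_1|<3d/4\}\subset B_d$, consider
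$$\phi=A\big(|x-x_1|^{-\mu}-(3d/4)^{-\mu}\big),\qquad A=\tfrac12u(x_1)(\theta s)^\mu\ge c\,d^\mu u(0).$$
We have $u\ge\phi$ on $\partial D$, and $cM\le|\nabla\phi|\le\mu/|x-x_1|$ in $D$. If $M$ is large and $d_0$ is small, then
$$|x-x_1|\,H(|\nabla\phi|)\le K\big((\mu d)^{1/2}+d\big)<1 .$$
Lemma 9 gives $u\ge\phi$ in $D$. Every point of $\overline B_{d/4}$ lies within distance $d/2$ of $x_1$, so Step 1 follows.

*Step 2: a two-phase barrier.* Let
$$\psi(x)=\frac d\mu\Big(\frac{d^\mu}{|x|^\mu}-1\Big).$$
On $\partial B_d$ we have $\psi=0$ and $|\nabla\psi|=1$. On $\{d/4\le|x|\le2d\}$ we have $2^{-\mu-1}\le|\nabla\psi|\le4^{\mu+1}$. So, for small $d_0$, both $\Gamma\psi$ and $\kappa\psi$ satisfy the gradient condition of Lemma 9 there.

Take $M$ with $c_1M\ge4^\mu\Gamma$. By Step 1, $u\ge\Gamma\psi$ on the boundary of $B_d\setminus\overline B_{d/4}$. By Lemma 9, the same holds inside.

Put $c_0=\kappa(1-2^{-\mu})/\mu$, and suppose that $u>-c_0d$ in $\overline B_{2d}$. Then $u\ge\kappa\psi$ on the boundary of $B_{2d}\setminus\overline B_d$. Since $\psi<0$ in this annulus, Lemma 9 applies and gives $u\ge\kappa\psi$ inside.

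Hence $\Gamma\psi^+-\kappa\psi^-$ touches $u$ from below at a zero of $u$ on $\partial B_d$. This contradicts (T). ∎

### 4.3. Proof of Theorem 7

For $\beta\in[0,1]$, consider the following statement.

> $(\mathrm I_\beta)$ For every $\rho<1$ there is $C_\rho$, independent of $u$, such that
> $$\Big(\frac{u^+(x)}{d(x)}\Big)^{a(x)}+\Big(\frac{u^-(x)}{d(x)}\Big)^{b(x)}\le C_\rho\,d(x)^{\beta-1}\quad\text{in }B_\rho\cap\{u\ne0\}.$$

Statement $(\mathrm I_0)$ holds because $|u|\le1$ and $d\le1$. We show that $(\mathrm I_\beta)$ implies $(\mathrm I_{\beta'})$ for $\beta'=\min(1,\beta+\varepsilon/2)$.

Fix $\rho<1$. Choose $R\le(1-\rho)/2$, depending only on $\rho$ and the data, so that $|a(x)-a(y)|\le\varepsilon/2$ whenever $|x-y|\le R$. Let $x_0\in B_\rho$.

We first check (6) for the pair $u^+,u^-$. Take $x,y\in\overline B_R(x_0)$ with $u(x)>0>u(y)$, and put $r=|x-y|$. Then $d(x)\le r\le1$. We claim that
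$$u(x)^{a(x)}\le Cr^{a(x)+\beta-1}.$$
If the exponent on the right is nonnegative, this follows from $(\mathrm I_\beta)$ in $B_{(1+\rho)/2}$. If it is negative, it follows from $u\le1$.

Since $u(x)/r\le1/r$, we deduce
$$\Big(\frac{u(x)}r\Big)^{a(x_0)}\le\max\Big\{1,\ r^{-\varepsilon/2}\Big(\frac{u(x)}r\Big)^{a(x)}\Big\}\le Cr^{\beta-1-\varepsilon/2}\le Cr^{\beta'-1-\varepsilon}.$$
The same argument applies to $u^-(y)$. So (6) holds with exponent $\beta'$. Proposition 6, evaluated at $x=x_0$, gives
$$u^+(x_0)^{a(x_0)}\,u^-(y)^{b(x_0)}\le C|x_0-y|^{\beta'}\qquad\text{for }y\in\overline B_R(x_0).\tag{15}$$

Now suppose $u(x_0)>0$, and put $d=d(x_0)$. If $d\ge\min(d_0,R/2)$ or $u(x_0)\le Md$, the bound in $(\mathrm I_{\beta'})$ at $x_0$ is immediate. Otherwise Lemma 10 gives a point $y$ with $|y-x_0|\le2d\le R$ and $u^-(y)\ge c_0d$. Inserting it in (15) and dividing by $d$, we obtain
$$\Big(\frac{u(x_0)}d\Big)^{a(x_0)}\le Cd^{\beta'-1}.$$
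The negative phase is symmetric. This proves $(\mathrm I_{\beta'})$.

After finitely many steps we reach $(\mathrm I_1)$, so $|u|\le Cd$ in $B_{3/4}$.

Let $x\in B_{1/2}$ with $u(x)\ne0$, and put $s=\min(d(x),\frac14)$. In $B_s(x)$ the function $u$ has a fixed sign and satisfies $|u|\le Cs$. By Lemma 8, $u$ is Lipschitz near $x$ with a uniform constant. Finally, a continuous function on a ball that is locally $C$-Lipschitz outside its zero set is $C$-Lipschitz, as one sees by restricting it to segments. ∎

## 5. Viscosity solutions and minimizers

Dividing $u$ by a positive constant changes only $K$, $\kappa$ and $\Gamma$. Also, $k$ may be increased at the cost of doubling $K$, so the two phases can be given the same $H$. By Lemma 5, applied to $\pm u$, and Theorem 7, it remains to verify (T).

**Proof of Theorem 3.** Suppose $\Gamma\psi^+-\kappa\psi^-$ touches $u$ from below at a zero $z$. Then $z\in\partial\{u>0\}$, so $\Gamma\le G(\kappa,\nabla\psi(z),z)$. This contradicts (2).

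Suppose it touches $-u$ from below at $z$. Then $\kappa(-\psi)^+-\Gamma(-\psi)^-$ touches $u$ from above. If $z\in\partial\{u>0\}$, we get $\kappa\ge G(\Gamma,-\nabla\psi(z),z)$, again contradicting (2).

Otherwise $z\in\{u\le0\}^\circ$, and $-u\ge\Gamma\psi^+$ near $z$. Then $\frac\Gamma2\psi+T\psi^2$ touches $-u$ from below at $z$ for every $T>0$. For large $T$ this contradicts Lemma 5, applied to $u$ in $\{u\le0\}^\circ$. Thus (T) holds. ∎

*Remark.* The same proof applies when both equations in (1) are replaced by $F(D^2u)=f$, with $F$ as in (3) and $f$ bounded and continuous. One takes $m_1=m_2=1$ and $k=1$.

**Proof of Theorem 4(i).** By localizing and rescaling, we may assume that $u$ is a bounded continuous local minimizer in $B_1$. Variations supported in one phase give $\Delta_{p(x)}u=f$ in $\{u>0\}$ and $\Delta_{q(x)}u=f$ in $\{u<0\}$.

Put $Q=\|Q_+\|_\infty+\|Q_-\|_\infty$. We prove (T) with $\kappa=1$ and any $\Gamma\ge4$ such that
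$$\Big(1-\frac1{\inf p}\Big)\Big(\frac\Gamma4\Big)^{\inf p}\ge4^{\sup q}+Q\tag{16}$$
and the same inequality holds with $p$ and $q$ exchanged. By symmetry, it suffices to exclude that $u\ge\Gamma\psi^+-\psi^-$ near a zero $z$, with $\psi$ as in (T). Suppose that this happens.

*A strict comparison function.* Put
$$\psi_0=\psi-|x-z|^2,\qquad\ell=\psi_0+T\psi_0^2,\qquad\alpha=\Gamma/2,$$
and define the vector fields
$$\mathbf A=|\alpha\nabla\ell|^{p(x)-2}\alpha\nabla\ell,\qquad\mathbf B=|2\nabla\ell|^{q(x)-2}\,2\nabla\ell .$$
At $z$ we have $\nabla\ell=\nabla\psi$ and $D^2\ell=D^2\psi_0+2T\nabla\psi\otimes\nabla\psi$. By (5), we can choose $T$ large and then a small ball $B$ centered at $z$ so that the following hold on $\overline B$:

* $\frac12\le|\nabla\ell|\le2$, $T|\psi_0|\le\frac12$ and $u\ge\Gamma\psi^+-\psi^-$;
* $\mathbf A$ and $\mathbf B$ are Lipschitz, with $\operatorname{div}\mathbf A,\operatorname{div}\mathbf B\ge\|f\|_\infty+1$ a.e.

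On $\overline B\setminus\{z\}$ we then have
$$\alpha\ell^+-2\ell^-\le\Gamma\psi_0^+-\psi_0^-<u .$$
Hence, for small $\eta>0$, the function $w=\alpha(\ell+\eta)^+-2(\ell+\eta)^-$ satisfies $w<u$ on $\partial B$ and $w(z)>u(z)$. The open set $D=B\cap\{w>u\}$ is nonempty and compactly contained in $B$. Replacing $u$ by $w$ on $D$ is an admissible variation, so
$$J(u;D)\le J(w;D).\tag{17}$$

*Comparing the energies.* Let
$$E_+=\Big(1-\frac1p\Big)|\alpha\nabla\ell|^p,\qquad E_-=\Big(1-\frac1q\Big)|2\nabla\ell|^q .$$
By (16), $E_+\ge E_-+Q$ in $B$. For $h=u$ and $h=w$, Young's inequality gives, almost everywhere,
$$\frac{|\nabla h^+|^p}p+\frac{|\nabla h^-|^q}q\ge\mathbf A\cdot\nabla h^+-\mathbf B\cdot\nabla h^--E_+\chi_{\{h>0\}}-E_-\chi_{\{h\le0\}}.$$
For $h=w$ equality holds a.e., since $\{w=0\}$ is a null set. Subtracting and integrating over $D$, we find
$$\begin{aligned}J(u;D)-J(w;D)\ge{}&\int_D\mathbf A\cdot\nabla(u^+-w^+)-\mathbf B\cdot\nabla(u^--w^-)+f(u-w)\\&+\int_{D\cap\{u\le0<w\}}(E_+-E_--Q).\end{aligned}$$
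The last integral is nonnegative. The functions $(w^+-u^+)\chi_D$ and $(u^--w^-)\chi_D$ are nonnegative Sobolev functions with compact support in $B$, and their sum is $(w-u)\chi_D$. Integration by parts therefore gives
$$\begin{aligned}J(u;D)-J(w;D)&\ge\int_D(w^+-u^+)\operatorname{div}\mathbf A+(u^--w^-)\operatorname{div}\mathbf B-f(w-u)\\&\ge\int_D(w-u)>0 .\end{aligned}$$
This contradicts (17). So (T) holds, and Theorem 7 applies. ∎

**Proof of Theorem 4(ii).** By [CKS, Theorem 1.2], every local minimizer is locally Hölder continuous. Let $\overline B_1\subset\Omega$ and put
$$E=\|u^+\|_{L^\infty(B_1)}^p+\|u^-\|_{L^\infty(B_1)}^q .$$
We may assume $E>0$. The function
$$\tilde u=(p/E)^{1/p}u^+-(q/E)^{1/q}u^-$$
is a continuous local minimizer of $J$ with $Q_\pm=f=0$, and $|\tilde u|\le2$ in $B_1$. The proof of part (i) gives $\|\nabla\tilde u\|_{L^\infty(B_{1/2})}\le C(n,p,q)$, which is the stated estimate. Translating and rescaling gives local Lipschitz continuity in $\Omega$. ∎
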